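\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\vac}{|0\rangle}

\title{Higher level Fock spaces and\\ quantum multiplication by divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which quiver varieties of affine type A have equivariant quantum cohomology generated by divisors.
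All do, apart from an explicit family.
This proves the generation conjecture of Maulik-Oblomkov for Hilbert schemes of points on $A_n$ surfaces, and answers a question of Maulik-Okounkov in the negative.
\end{abstract}

\section{Introduction}

Our purpose is to decide when the equivariant quantum cohomology of a quiver variety of affine type A is generated by divisors.
Here and below we work over the field of fractions of the equivariant and quantum parameters.
Generation is then equivalent to simplicity of the joint spectrum of quantum multiplication by divisors.
These operators are known explicitly, so when generation holds they determine the whole ring.

Okounkov-Pandharipande \cite{OP} proved generation for the Hilbert scheme of points on $\bbC^2$.
Maulik-Oblomkov \cite{MOb} computed the divisor operators for the Hilbert scheme of points on the minimal resolution $A_n$ of $\bbC^2/\bbZ_{n+1}$, and conjectured that their joint spectrum is simple.
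This \emph{generation conjecture} is a hypothesis in their reconstruction of the genus zero theory, and in the comparison with the symmetric product in \cite{CG}.
Maulik-Okounkov \cite{MOk} computed the divisor operators for all quiver varieties and proved generation for framed sheaves of any rank on $\bbC^2$.
In their introduction they ask whether it holds for every quiver variety.
As far as we know, both the conjecture and the question have remained open.

Consider the cyclic quiver with $N\geq2$ vertices and its affine Weyl group $W$.
A quiver variety with dimension vectors $v,w$ has level $L=\sum w_i$ and weight $\mu=\sum w_i\Lambda_i-\sum v_i\alpha_i$.

\begin{thm}[Theorem \ref{thm:main}]
For any generic stability condition, the equivariant quantum cohomology is generated by divisors unless
\begin{equation}\label{eq:exc}
 \sum w_i\Lambda_i=L\Lambda_j,\qquad \mu\in W(L\Lambda_j-d\delta),\qquad 2\leq d\leq\min(L,N)
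\end{equation}
for some $j$ and $d$.
In that case divisors generate a subalgebra of codimension $\binom{L}{d}\binom{N}{d}(d!-1)$.
\end{thm}

The Hilbert schemes of $A_n$ are quiver varieties of level one \cite{Ku}, so we obtain the following.

\begin{cor}
The generation conjecture holds for $\operatorname{Hilb}^m(A_n)$ for all $m,n\geq1$.
\end{cor}

The exceptions show that the question of Maulik-Okounkov has a negative answer.
The smallest one has $N=L=d=2$.
It is a variety of dimension $8$ whose cohomology has rank $16$, and divisors generate a subalgebra of dimension $15$.

The method is taken from Kodera's construction \cite{K2} of affine Yangian actions on higher level Fock spaces, which follows Uglov \cite{U} and Takemura-Uglov \cite{TU}.
There the rotation of the Dynkin diagram is realized by an operator that moves the factors of semi-infinite wedges.
Conjugation by it carries the Yangian of finite type to the missing vertex.
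We conjugate by the whole affine Weyl group, and so carry the Yangian of $\fsl_2$ at a vertex to every real root.
What we transport is the relation that two fixed points have the same eigenvalues.
At a vertex the eigenvalues are given by the Bethe ansatz.
For a real root adapted to a given partition there is a single Bethe root, and it remembers two runners of the abacus.
The exceptions come from an invariant subspace of the Fock space built from exterior powers.

Some of our tools have precedents.
Reduction modulo the weight of the symplectic form is used in \cite{OP,MOb}, and the limit of distant framing parameters in \cite{MOk}.
The Weyl group equivariance of the divisor operators is the affine version of that of the trigonometric Casimir connection \cite{TL}; see also \cite{GNW}.

Section \ref{sec:quiver} collects the results of \cite{MOk} that we need and defines the equivalence relation on fixed points.
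Section \ref{sec:Fock} studies it on the Fock space.
Section \ref{sec:main} contains the main theorem and its proof.

\section{Quiver varieties and quantum multiplication}\label{sec:quiver}

\subsection{Quiver varieties of affine type A}

The vertices are indexed by $\bbZ/N\bbZ$, and dimension vectors are identified with elements of the root lattice.
The torus $T$ that scales the two families of arrows and the framing has
\[
 H_T(\mathrm{pt})=\bbC[t_1,t_2,a_1,\ldots,a_L].
\]
We put $\hbar=t_1+t_2$.

Transposition of quiver data reverses the sign of the stability parameter $\theta$.
If $\theta\cdot\delta>0$, then $\theta$ is $W$-conjugate to the standard parameter, for which a representation is stable when the framing generates it.
Reflection functors \cite{N} give the corresponding equivariant isomorphisms, and they move $\mu$ within its $W$-orbit.
Hence it suffices to treat the standard stability.
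We fix $w$ and write $X(v)$ for the resulting variety.

The space $H^2_T(X(v))$ is spanned by equivariant parameters and the first Chern classes of the tautological bundles $\cV_i$ \cite{MN}.
For $\lambda\in\bbC^N$ put $c_1(\lambda)=\sum\lambda_ic_1(\cV_i)$.
A curve on which the $\cV_i$ have degrees $\beta_i\geq0$ is counted with the monomial $q^\beta=\prod q_i^{\beta_i}$.

Let $\cO$ be the localization of $H_T(\mathrm{pt})$ at the prime ideal $(\hbar)$, and let $H^v=H_T(X(v))\otimes\cO$.
The set $P^v$ of fixed points is finite, and no tangent weight is a multiple of $\hbar$.
Therefore $H^v$ has an $\cO$-basis of orthogonal idempotents $[p]$ $(p\in P^v)$ for the cup product.

\subsection{Quantum multiplication by divisors}

\begin{thm}[\cite{MOk}]\label{thm:MO}
A Lie algebra $\g$ with an invariant form acts on the localization of $\bigoplus_vH^v$, for every $w$, with the following properties.
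The root space $\g_\beta$ raises $v$ by $\beta$ and is dual to $\g_{-\beta}$.
Let $\Omega_\beta\in\g_\beta\otimes\g_{-\beta}$ be the canonical tensor, and let $C_\beta$ be its image under multiplication.
\begin{enumerate}
\item[(i)] The algebra $\g$ contains Nakajima's $\hat{\fsl}_N$, with Chevalley generators $e_i\in\g_{-\alpha_i}$ and $f_i\in\g_{\alpha_i}$ such that $C_{\alpha_i}=f_ie_i$.
It has the same roots and the same real root spaces.
The space $\g_\delta$ is abelian of dimension $N$, and $[y,x]=(x,y)L$ for $x\in\g_\delta$, $y\in\g_{-\delta}$.
\item[(ii)] After each $q_i$ is multiplied by a suitable sign, quantum multiplication by $c_1(\lambda)$ differs by a scalar from
\[
 M_\lambda(q)=c_1(\lambda)+\hbar\sum_{\beta>0}(\lambda\cdot\beta)\frac{q^\beta}{1-q^\beta}\,C_\beta .
\]
\item[(iii)] The stable envelope for the framing torus identifies the $\g$-module with a tensor product of $L$ modules of level one.
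In the fixed point bases it is invertible over $\cO$ and diagonal modulo $\hbar$.
Under it, $c_1(\lambda)-\sum_bc_1(\lambda)^{(b)}$ is a linear combination of the operators $\Omega_\beta^{(bc)}$ with $\beta>0$ and $b\neq c$.
\end{enumerate}
\end{thm}

Here superscripts indicate tensor factors.
See \cite[Chapters 3, 5 and 10]{MOk}.
The root multiplicities in (i) are a special case of \cite{BD,SV}.
They imply that the orthogonal complement of $\hat{\fsl}_N$ in $\g_\delta$ is a line commuting with $\hat{\fsl}_N$, so that $\g_\delta$ is abelian.
Only finitely many $C_\beta$ are nonzero on $H^v$, so $M_\lambda(q)$ is rational in $q$.

\subsection{The limit $\hbar\to0$}

The idempotents $[p]$ lift uniquely to orthogonal idempotents $\psi_p$ for the quantum product on $H^v[[q]]$.
Since $X(v)$ is symplectic, all quantum corrections are divisible by $\hbar$ \cite[Chapter 7]{MOk}.
By uniqueness of the lift,
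\begin{equation}\label{eq:idem}
 \psi_p\equiv[p]\pmod{q},\qquad \psi_p\equiv[p]\pmod{\hbar}.
\end{equation}
The $\psi_p$ form a common eigenbasis of the $M_\lambda(q)$.

\begin{dfn}
For $p,p'\in P^v$, we write $p\sim p'$ if every $M_\lambda(q)$ has the same eigenvalue on $\psi_p$ and on $\psi_{p'}$.
\end{dfn}

The dimension of the subalgebra generated by divisors is the number of equivalence classes.
We now describe $\sim$ without expanding in $q$.

Let $\cR$ be the localization of $\bbC[t_1,t_2,a,q]$ at $(\hbar)$.
Let $\cA^v$ be the unital algebra generated by the $M_\lambda(q)$ on $H^v$ over the fraction field of $\cR$.
For a subspace $Z$ of vectors or of matrices over this field, let $\bar Z$ be the reduction modulo $\hbar$ of the set of elements of $Z$ with entries in $\cR$.

\begin{lem}\label{lem:limit}
The algebra $\bar\cA^v$ consists of the matrices that are diagonal in the basis $[p]$ and constant on the equivalence classes.
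\end{lem}

\begin{proof}
The localization $\cR'$ of $\cO[[q]]$ at $(\hbar)$ is a discrete valuation ring containing $\cR$, with the same uniformizer.
A saturated sublattice is a direct summand, so the operation $Z\mapsto\bar Z$ commutes with extension of scalars to $\cR'$.
Over the fraction field of $\cR'$, the algebra consists of the matrices that are diagonal in the basis $\psi_p$ and constant on classes.
Now apply (\ref{eq:idem}).
\end{proof}

\section{Higher level Fock spaces}\label{sec:Fock}

\subsection{Semi-infinite wedge basis}

Choose $\kappa_1,\ldots,\kappa_L\in\{0,\ldots,N-1\}$ so that each $i$ occurs $w_i$ times.
A fixed point is an $L$-tuple of partitions $p=(p^1,\ldots,p^L)$.
The cell of $p^b$ in row $x$ and column $y$ has color $\kappa_b+y-x \bmod N$ and weight $a_b+(y-1)t_1+(x-1)t_2$.
The weights of $\cV_i$ at $p$ are those of the cells of color $i$.

Thus the basis of $\bigoplus_vH^v$ is indexed like that of the level $L$ Fock space with multi-charge $(\kappa_b)$ in \cite{K2}.
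The factors of the semi-infinite wedge attached to $p$ are recorded by the sets of \emph{beads}
\[
 \B^b=\{\kappa_b+p^b_x-x+1\mid x\geq1\}\subset\bbZ\qquad(b=1,\ldots,L).
\]
We call $\B^b$ the bead set of $p^b$ with charge $\kappa_b$.

An \emph{$i$-site} of $p$ is an addable or removable cell of color $i$.
The $i$-sites of $p^b$ correspond to the integers $k\equiv i$ such that exactly one of $k,k+1$ lies in $\B^b$.
The site is addable if $k\in\B^b$, and removable otherwise.
Its weight is
\begin{equation}\label{eq:weight}
 u=a_b+(k-\kappa_b)t_1+\hbar\cdot\#\{k'\in\B^b\mid k'>k+1\}.
\end{equation}
In particular, distinct $i$-sites have distinct weights modulo $\hbar$.

\subsection{Yangian action at a vertex}

Fix $i$.
Let $A$ and $R$ be the sets of addable and removable $i$-sites of $p$, and let $u_s$ be the weight of a site $s$.
Adding or removing cells of color $i$ does not change $A\cup R$.
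We call the span of the fixed points related in this way a \emph{block}.
Its basis is indexed by the subsets $R$ of the set of sites.

The localization formulas for the Hecke correspondences (see \cite{VV,K1}) take the following form, after each $[p]$ is rescaled by a unit of $\cO$ to a vector $|R\rangle$:
\begin{equation}\label{eq:ef}
 \begin{aligned}
 e_i|R\rangle&=\sum_{r\in R}\ \prod_{s\in A}\frac{u_r-u_s+\hbar}{u_r-u_s}\ |R\setminus r\rangle,\\
 f_i|R\rangle&=\sum_{s\in A}\ \prod_{r\in R}\frac{u_s-u_r-\hbar}{u_s-u_r}\ |R\cup s\rangle .
 \end{aligned}
\end{equation}
These are also the formulas for cotangent bundles of Grassmannians.
By \cite{V} they extend to an action of the Yangian of $\fsl_2$, in which $h_i=|A|-|R|$ and Drinfeld's element $J(h_i)$ acts as
\begin{equation}\label{eq:J}
 J(h_i)=-K_i+\hbar f_ie_i,\qquad K_i=\sum_{r\in R}u_r-\sum_{s\in A}u_s+\hbar|R| .
\end{equation}
Recall that $J(h_i)$ transforms under $\fsl_2$ in the same way as $h_i$.

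Write $\doteq$ for equality up to an operator that is scalar on each $H^v$.
With $\mathcal{W}_i$ the framing space, the character of
$\mathcal{W}_i+e^{t_1}\cV_{i-1}+e^{t_2}\cV_{i+1}-(1+e^\hbar)\cV_i$ at $p$ is $\sum_Ae^{u_s}-\sum_Re^{u_r+\hbar}$.
Its part of degree one gives
\begin{equation}\label{eq:K}
 K_i\doteq 2c_1(\cV_i)-c_1(\cV_{i-1})-c_1(\cV_{i+1}).
\end{equation}

The Bethe equations
\begin{equation}\label{eq:Bethe}
 x_r-u_r=q\,(x_r-u_r+\hbar)\prod_{\substack{s\in A\cup R\\ s\neq r}}\frac{x_r-u_s+\hbar}{x_r-u_s}
 \prod_{r'\in R\setminus r}\frac{x_r-x_{r'}-\hbar}{x_r-x_{r'}+\hbar}\quad(r\in R)
\end{equation}
have a unique power series solution $x_r=u_r+O(q)$.
Put $\cE=\sum_r(x_r-u_r)$.
Then $\cE=\hbar\gamma q+O(q^2)$, where
\begin{equation}\label{eq:gamma}
 \begin{split}
 \gamma&=\sum_{r\in R}\ \prod_{s\in A}\frac{u_r-u_s+\hbar}{u_r-u_s}\prod_{r'\in R\setminus r}\frac{u_r-u_{r'}-\hbar}{u_r-u_{r'}}\\
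 &\equiv|R|+\hbar\sum_{r\in R,\ s\in A}\frac{1}{u_r-u_s}\pmod{\hbar^2}.
 \end{split}
\end{equation}

\begin{prop}\label{prop:Bethe}
If $p\sim p'$, then every $c_1(\cV_j)$ has the same restriction to $p$ and to $p'$.
Moreover, for every $i$, the $i$-sites of $p$ and those of $p'$ give the same series $\cE$.
\end{prop}

\begin{proof}
The first assertion follows by setting $q=0$.

For the second, put $q_i=q$ and $q_j=0$ for $j\neq i$.
The operator attached to $c_1(\cV_i)$ becomes $c_1(\cV_i)+\hbar\frac{q}{1-q}f_ie_i$.
It preserves the blocks, and on each block it differs by a constant from
\[
 \sum_{r\in R}u_r+\hbar\frac{q}{1-q}f_ie_i .
\]
When the $u_s$ are independent variables, this is the divisor operator of the cotangent bundle of a Grassmannian.
Its eigenvalues are the sums $\sum x_r$ of the solutions of (\ref{eq:Bethe}), one for each $R$ \cite{GRTV}.
(The additive normalization is confirmed by letting all $u_s-u_{s'}\to\infty$.)

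Lifting idempotents gives corresponding eigenvectors $|R\rangle+O(q)$.
Their coefficients have in their denominators only the tangent weights $u_s-u_{s'}$ and $u_s-u_{s'}+\hbar$.
These do not vanish for the weights (\ref{eq:weight}), so the eigenbasis specializes.
The vector $\psi_p$ is an eigenvector with nonzero coefficient along the member of this basis indexed by $p$.
Its eigenvalue is therefore $c_1(\cV_i)|_p+\cE$.
\end{proof}

\subsection{Affine Weyl group action}

Let $s_i\in W$ act on $\bbZ$ by exchanging $k$ and $k+1$ for all $k\equiv i$.
This gives an action of $W$ on bead sets, and hence on fixed points.
Put $T_i=\exp(e_i)\exp(-f_i)\exp(e_i)$, which is invertible over $\cO$.
Modulo $\hbar$, the formulas (\ref{eq:ef}) describe a tensor power of $\bbC^2$.
So $T_i[p]$ is congruent to a nonzero multiple of $[s_ip]$.

\begin{prop}\label{prop:Weyl}
If $p\sim p'$, then $gp\sim gp'$ for all $g\in W$.
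\end{prop}

\begin{proof}
Let $W$ act on $\lambda$ dually to its action on roots.
Write $\lambda=\lambda^++\lambda^-$ with $s_i\lambda^\pm=\pm\lambda^\pm$.
Then $\lambda_i^+=0$, so $c_1(\lambda^+)$ commutes with $e_i$ and $f_i$.
By (\ref{eq:K}) we have $c_1(\lambda^-)\doteq\frac12\lambda_iK_i$.
Since $T_i$ changes the sign of $J(h_i)$, formula (\ref{eq:J}) gives
\[
 T_iK_iT_i^{-1}=J(h_i)+\hbar e_if_i\doteq-K_i+2\hbar f_ie_i .
\]
Therefore $T_ic_1(\lambda)T_i^{-1}\doteq c_1(s_i\lambda)+\hbar\lambda_if_ie_i$.

Conjugation by $T_i$ is an automorphism of $\g$ preserving the form.
It sends $C_\beta$ to $C_{s_i\beta}$ for positive $\beta\neq\alpha_i$, and $f_ie_i$ to $e_if_i\doteq f_ie_i$.
Using $1+\frac{q_i}{1-q_i}=-\frac{q_i^{-1}}{1-q_i^{-1}}$, we obtain
\[
 T_iM_\lambda(q)T_i^{-1}\doteq M_{s_i\lambda}(q'),\qquad\text{where }(q')^\beta=q^{s_i\beta}.
\]
The substitution $q\mapsto q'$ is an automorphism of $\cR$.
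Thus $T_i \bmod\hbar$ conjugates $\bar\cA^v$ to $\bar\cA^{v'}$, where $T_iH^v=H^{v'}$.
The assertion for $g=s_i$ now follows from Lemma \ref{lem:limit}.
\end{proof}

\section{Joint spectrum of the divisor operators}\label{sec:main}

\subsection{Main Theorem}

For $k\in\bbZ$, the $k$-th \emph{runner} of $p^b$ is
\[
 \B^b_k=\{n\in\bbZ\mid k+nN\in\B^b\}.
\]
It is the bead set of a partition $\nu^b_k$ with some charge, and $\nu_k^b$ depends only on $k\bmod N$.
The partitions $\nu_k^b$ form the $N$-quotient of $p^b$, and the charges determine its $N$-core.
We call the cells of $\nu^b_k$ \emph{particles} in the component $b$ and on the runner $k$.

We use three standard facts.
The numbers of cells of each color in $p^b$ determine its core and its number of particles.
The sum of the charges of $\B_1^b,\ldots,\B_N^b$ is $\kappa_b-N$.
The cores form the $W$-orbit of the empty partition.

\begin{dfn}
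Suppose that all $\kappa_b$ are zero.
A fixed point is \emph{free} if all its cores are empty and no two of its particles share a component or a runner.
\end{dfn}

A free point with $d$ particles has $v=d\delta$.
There are $\binom Ld\binom Nd\,d!$ such points.

\begin{lem}\label{lem:key}
Let $p\sim p'$ and $p\neq p'$.
Then all $\kappa_b$ are equal.
Relabel the vertices so that they are zero.
Then for some $g\in W$, the points $gp$ and $gp'$ are free and differ by a permutation of their nonempty components.
\end{lem}

We postpone the proof to the next subsection and first establish the converse.

\begin{prop}\label{prop:free}
Two free points that differ by a permutation of their nonempty components are equivalent.
\end{prop}

\begin{proof}
Let $F=\bigoplus_vF^v$ be the level one module with $w=\Lambda_0$, and let $\vac$ span $F^0$.
The space $S=F^\delta$ has as a basis the $N$ partitions with empty core and one particle.
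The map $\g_\delta\to S$, $x\mapsto x\vac$, is injective by Theorem \ref{thm:MO} (i), hence bijective.

For a set $\Sigma$ of $d$ components, let $Z_\Sigma\subset F^{\otimes L}$ consist of the antisymmetric tensors in $S^{\otimes\Sigma}$, with $\vac$ in the other factors.
We claim that $Z=\bigoplus_\Sigma Z_\Sigma$ is invariant under every $M_\lambda(q)$.

By Theorem \ref{thm:MO}, $M_\lambda(q)$ is the sum of $\sum_bM_\lambda(q)^{(b)}$ and a combination of the $\Omega^{(bc)}_\beta$ with $\beta>0$ and $b\neq c$.
On the factor $b$, the operator $M_\lambda(q)^{(b)}$ depends on $b$ only through the term $(\lambda\cdot v^b)a_b$, where $v^b$ is the dimension vector of that factor.
So $\sum_bM_\lambda(q)^{(b)}$ preserves $Z_\Sigma$.
The operator $\Omega_\beta^{(bc)}$ lowers $v^c$ by $\beta$.
Every nonempty partition has a cell of color $0$.
Hence this operator kills $Z_\Sigma$ unless $c\in\Sigma$ and either $\beta_0=0$ or $\beta=\delta$.

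Suppose $\beta_0=0$.
If $b\notin\Sigma$, then $\Omega_\beta^{(bc)}Z_\Sigma=0$, because $\g_\beta\vac=0$.
Let $b\in\Sigma$.
The space $S$ has weight zero for the $\fsl_2$ attached to $\beta$, so $\g_\beta$ and $\g_{-\beta}$ have the same kernel $S_0$ in $S$.
The space $F^{\delta-\beta}$ is spanned by a single hook, so $\dim S/S_0\leq1$.
Thus $\Omega_\beta$ factors through $(S/S_0)^{\otimes2}$ and kills antisymmetric tensors.

Suppose $\beta=\delta$.
For $x\in\g_\delta$ and $\xi\in F$ we have
\[
 \Omega_\delta(\xi\otimes x\vac)=x\xi\otimes\vac .
\]
If $b\notin\Sigma$, this moves the factor $c$ to the position $b$, and so maps $Z_\Sigma$ into $Z$.
If $b\in\Sigma$, take $\xi=x'\vac$.
The result is symmetric in $x$ and $x'$, since $\g_\delta$ is abelian.
So antisymmetric tensors are killed, and the claim is proved.

It follows that $\bar Z$ is invariant under $\bar\cA^{d\delta}$.
By Theorem \ref{thm:MO} (iii), $\bar Z$ has a basis of vectors $\sum_{\sigma\in\mathfrak{S}_d}z_\sigma[\sigma p]$ with all $z_\sigma\neq0$, one for each orbit of free points.
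These vectors have disjoint supports.
A diagonal matrix preserving $\bar Z$ is therefore constant on each orbit.
Lemma \ref{lem:limit} completes the proof.
\end{proof}

\begin{thm}\label{thm:main}
The quantum cohomology of $X(v)$ is generated by divisors unless (\ref{eq:exc}) holds.
If (\ref{eq:exc}) holds, divisors generate a subalgebra of codimension $\binom Ld\binom Nd(d!-1)$.
\end{thm}

\begin{proof}
By Lemma \ref{lem:key} and Propositions \ref{prop:Weyl} and \ref{prop:free}, the classes with more than one element are, after relabeling the vertices, exactly the $W$-translates of the $\mathfrak{S}_d$-orbits of free points with $d\geq2$ particles.
They occur precisely in the case (\ref{eq:exc}).
There are then $\binom Ld\binom Nd$ of them, each with $d!$ elements.
\end{proof}

\subsection{Proof of Lemma \ref{lem:key}}

Let $p\sim p'$ and $p\neq p'$.
Objects attached to $p'$ carry a prime.
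Comparing the coefficients of $a_b$ in $c_1(\cV_j)$, we see that $p^b$ and $p'^b$ have the same numbers of cells of each color.
So their runners have the same charges, and they have the same number of particles.

For integers $k\not\equiv l\bmod N$, put
\[
 A^b(k,l)=\B_k^b\setminus\B_l^b,\quad R^b(k,l)=\B_l^b\setminus\B^b_k,\quad m_b(k,l)=|A^b(k,l)|-|R^b(k,l)| .
\]
The number $m_b(k,l)$ is a difference of charges, so it is the same for $p$ and $p'$.
Since $\B^b_{l+N}=\B^b_l-1$, we have $m_b(k,l+N)=m_b(k,l)+1$.
Put $m=\sum_bm_b$.

Every real root is $W$-conjugate to a simple root.
Hence there is $g\in W$ with $g(l)=g(k)+1$.
We fix one for each pair $(k,l)$, and put $i=g(k)\bmod N$.
The addable and removable $i$-sites in the component $b$ of $gp$ are indexed by $A^b(k,l)$ and $R^b(k,l)$.
By (\ref{eq:weight}), the site $n$ has weight
\begin{equation}\label{eq:site}
 u\equiv a_b+(g(k)-\kappa_b+nN)t_1\pmod\hbar .
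\end{equation}
By Propositions \ref{prop:Weyl} and \ref{prop:Bethe}, the $i$-sites of $gp$ and of $gp'$ give the same series $\cE$.
Let $\cE_b$ be the series formed from the sites in the component $b$ alone, and put $\Delta_b(k,l)=\cE_b-\cE_b'$.

We begin with three lemmas.

\begin{lem}\label{lem:separate}
Suppose $\Delta_b(k,l)\neq0$.
Then $m(k,l)=0$.
If moreover $m_b(k,l)=0$, then $m_c(k,l)=0$ for all $c$.
\end{lem}

\begin{proof}
Replace every $a_c$ by $a_c/\varepsilon$, and write (\ref{eq:Bethe}) in the unknowns $x_r-u_r$.
For $r$ in the component $b$, the factors coming from the other components have the product
\[
 1+\varepsilon\hbar\sum_{c\neq b}\frac{m_c}{a_b-a_c}+O(\varepsilon^2).
\]
To first order in $\varepsilon$, this only rescales $q$.
Hence
\[
 \cE=\sum_b\cE_b+\varepsilon\hbar\sum_{b<c}\frac{q\partial_q(m_c\cE_b-m_b\cE_c)}{a_b-a_c}+O(\varepsilon^2).
\]
The series $\cE_b$ do not depend on $a$ and have no constant term.
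We conclude that $\sum_c\Delta_c=0$ and $m_c\Delta_b=m_b\Delta_c$ for all $b,c$.
Summing the last equation over $c$ gives $m\Delta_b=0$.
Both assertions follow.
\end{proof}

In the next two lemmas we drop the index $b$, and write $\B_k^{\,\complement}$ for the complement of $\B_k$ in $\bbZ$.
Note that
\begin{equation}\label{eq:ineq}
 R(k,l+nN)=\emptyset\ \text{ for all }n>0\quad\Longleftrightarrow\quad\max\B_l\leq\min\B_k^{\,\complement}.
\end{equation}

\begin{lem}\label{lem:extremal}
Suppose that (\ref{eq:ineq}) holds for both $p^b$ and $p'^b$, and that $R(k,l)$ and $R'(k,l)$ are not both empty.
If $\Delta_b(k,l)=0$, then $\nu_k=\nu'_k$ and $\nu_l=\nu_l'$.
\end{lem}

\begin{proof}
By (\ref{eq:ineq}), each of $R=R(k,l)$ and $R'=R'(k,l)$ has at most one element.
By (\ref{eq:gamma}) they have the same size.
So $R=\{n_0\}$ with $n_0=\max\B_l=\min\B_k^{\,\complement}$, and similarly $R'=\{n_0'\}$.
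With $A=A(k,l)$ we have
\[
 \B_k=\{n<n_0\}\cup\{n\in A\mid n>n_0\},\qquad \B_l=\{n\leq n_0\}\setminus A .
\]
There is a single Bethe root, so (\ref{eq:Bethe}) reads
\[
 q=\prod_{s\in A\cup R}\frac{\cE_b+u_{n_0}-u_s}{\cE_b+u_{n_0}-u_s+\hbar}.
\]
The series $\cE_b$ is not constant, so it determines the rational function on the right.
No factors cancel, since the $u_s$ are distinct modulo $\hbar$.
Thus $\cE_b$ determines the set of differences $u_s-u_{n_0}$.
By (\ref{eq:site}) we get $A-n_0=A'-n_0'$.
Therefore $\B_k',\B_l'$ are translates of $\B_k,\B_l$, and they define the same partitions.
\end{proof}

\begin{lem}\label{lem:narrow}
Suppose that $R(k,l+nN)=\emptyset$ for all $n>0$ and $A(k,l+nN)=\emptyset$ for all $n<0$.
Then $|\nu_k|+|\nu_l|\leq1$.
If equality holds, then $m_b(k,l)=0$.
\end{lem}

\begin{proof}
The assumptions mean that $\max\B_l\leq\min\B_k^{\,\complement}$ and $\max\B_k\leq\min\B_l^{\,\complement}$.
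The number $\max\B_k-\min\B_k^{\,\complement}$ is $-1$ if $\nu_k$ is empty, and is the largest hook length of $\nu_k$ otherwise.
Adding the two inequalities gives the first assertion.
If there is one particle, both inequalities are equalities, and $|A(k,l)|=|R(k,l)|=1$.
\end{proof}

We call a component $b$ \emph{moving} if $p^b\neq p'^b$.
The rest of the proof has five steps.

\medskip
\noindent\textbf{Step 1. A moving component has one particle, and all $\kappa_c$ and all cores agree.}
Let $b$ be moving, and choose $k$ with $\nu_k^b\neq\nu_k'^b$.
Let $l$ run through a fixed residue class other than that of $k$.
Let $l^+$ be the largest $l$ for which $R^b(k,l)$ or $R'^b(k,l)$ is nonempty.
Let $l^-$ be the smallest $l$ for which $A^b(k,l)$ or $A'^b(k,l)$ is nonempty.

Since $A^b(k,l)=R^b(l,k)$, Lemma \ref{lem:extremal} applies to the pairs $(k,l^+)$ and $(l^-,k)$.
It gives $\Delta_b(k,l^+)\neq0$ and $\Delta_b(l^-,k)\neq0$.
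By Lemma \ref{lem:separate}, $m(k,l^+)=m(k,l^-)=0$.
As $m(k,l)$ is strictly increasing in $l$, we have $l^+=l^-$.
Hence Lemma \ref{lem:narrow} applies to both $p^b$ and $p'^b$, with $l=l^+$.

One of $\nu_k^b,\nu_k'^b$ is nonempty, say $\nu_k^b$.
It is then a single cell, $\nu_l^b$ is empty, and $m_b(k,l^+)=0$.
By Lemma \ref{lem:separate}, $m_c(k,l^+)=0$ for all $c$.

This holds for every residue class other than that of $k$.
So $p^b$, and hence $p'^b$, has exactly one particle.
Moreover, the charges of the runners of any two components differ by a constant independent of the runner.
Summing over the runners and using $0\leq\kappa_c<N$, we see that this constant is zero.
Thus all $\kappa_c$ agree, and so do all cores.

\medskip
We relabel the vertices so that all $\kappa_c$ are zero.
By Proposition \ref{prop:Weyl} we may assume that all cores are empty.
From now on, $k,k',j$ lie in $\{1,\ldots,N\}$.
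Such a runner is $\{n<0\}$ if it carries no particle, and $\{n<-1\}\cup\{0\}$ if it carries one.
Fix a moving component $b$, with its particle on the runner $k$ in $p$ and on the runner $k'\neq k$ in $p'$.

For a finite set $Y\subset\bbZ$, write $Y(z)=\sum_{n\in Y}z^n$.
Consider the coefficient of $\hbar$ in (\ref{eq:gamma}).
By (\ref{eq:site}), its poles in $a_b-a_c$ determine the Laurent polynomial
\[
 \Phi_{bc}=R^b(z)A^c(z^{-1})-A^b(z)R^c(z^{-1})\qquad(c\neq b).
\]
So $\Phi_{bc}=\Phi'_{bc}$ for every pair $(k,l)$.

\medskip
\noindent\textbf{Step 2. We have $|\nu_k^c|+|\nu_j^c|\leq1$ and $|\nu_k'^c|+|\nu_j'^c|\leq1$ for all $c$ and all $j\neq k$.}
This is known if $c$ is moving, so suppose $p^c=p'^c$.
For the pair $(k,j+nN)$ we have
\[
 (A^b-R^b)(z)-(A'^b-R'^b)(z)=(1-z^{-1})(1+\delta_{jk'}z^{-n})\neq0 .
\]
If $n>0$, then $R^b=R'^b=\emptyset$, and $\Phi_{bc}=\Phi_{bc}'$ forces $R^c=\emptyset$.
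If $n<0$, then $A^b=A'^b=\emptyset$, and in the same way $A^c=\emptyset$.
Now apply Lemma \ref{lem:narrow}.

\medskip
Consider the pair $(k,j)$.
By Step 2, each component is of one of three kinds.
It is of type $+$ if it has a particle on the runner $k$, and then $A=\{0\}$ and $R=\{-1\}$.
It is of type $-$ if it has a particle on the runner $j$, and then $A=\{-1\}$ and $R=\{0\}$.
Otherwise it has no sites.

\medskip
\noindent\textbf{Step 3. The particle of a moving component is alone on its runner, in both $p$ and $p'$.}
Take $j=k'$.
The polynomial $\Phi_{bc}$ equals $z^{-1}-z$ if $b$ and $c$ are both of type $+$.
It equals $z-z^{-1}$ if both are of type $-$, and it vanishes otherwise.
The component $b$ is of type $+$ in $p$ and of type $-$ in $p'$.
Hence $\Phi_{bc}=\Phi'_{bc}=0$ for all $c\neq b$, which is the assertion.

\medskip
\noindent\textbf{Step 4. Every other particle is alone on its runner and in its component.}
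Let $j$ be a runner on which $p$ has a particle in a component that is not moving.
By Step 3, no particle on this runner belongs to a moving component, and $j\neq k,k'$.
For the pair $(k,j)$, the component $b$ of $p'$ has no sites.
Therefore $\gamma=\gamma'$ does not depend on $a_b$.

In $p$, the only component of type $+$ is $b$.
Let $\mathcal C\neq\emptyset$ be the set of components of type $-$.
Choose $g$ to be a permutation of $\{1,\ldots,N\}$, extended periodically, with $g(k)=1$ and $g(j)=2$.
For $c\in\mathcal C\cup\{b\}$, let $u^c_0$ and $u^c_{-1}$ be the weights of the two sites.
Let $h_c$ be the number of particles of $p^c$ on runners other than $k$ and $j$.
Each runner carries at most one particle of $p^c$ by Step 2, so (\ref{eq:weight}) gives
\[
 u_0^c-u_{-1}^c=Nt_1-(N-1-h_c)\hbar,\qquad h_b=0 .
\]

Fix $c\in\mathcal C$.
The summand of (\ref{eq:gamma}) with $u_r=u^b_{-1}$ has a simple pole along $u^b_{-1}=u^c_{-1}$.
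This pole must cancel.
Reducing modulo $\hbar$, we see that the only other denominator that can be proportional to $u_{-1}^b-u_{-1}^c$ is $u_0^c-u_0^b$.
It occurs in the summand with $u_r=u_0^c$.
So the two linear forms agree up to sign, and $h_c=h_b=0$.
Thus $p^c$ has only one particle.

The two residues are $G(u^c_{-1})$ and $G(u_0^c)$, up to nonzero factors that depend only on $t_1,t_2$, where
\[
 G(x)=\prod_{c'\in\mathcal C\setminus c}\frac{(x-u_{-1}^{c'}+\hbar)(x-u_0^{c'}-\hbar)}{(x-u_{-1}^{c'})(x-u_0^{c'})} .
\]
Suppose there is $c'\in\mathcal C\setminus c$.
As functions of $a_{c'}$, the two residues have nonempty finite sets of poles that differ by the nonzero shift $u_0^c-u_{-1}^c$.
So they cannot cancel.
Hence $\mathcal C=\{c\}$.

\medskip
\noindent\textbf{Step 5. Conclusion.}
By Steps 1, 3 and 4 the point $p$ is free, and by symmetry so is $p'$.
They have the same nonempty components.
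Let $o_j\in\{0,1\}$ be the number of particles of $p$ on the runner $j$.
For the pair $(k,j)$, formula (\ref{eq:site}) gives
\[
 K_i|_{gp}\equiv Nt_1(o_j-o_k)\pmod\hbar .
\]
By (\ref{eq:K}) and Propositions \ref{prop:Weyl} and \ref{prop:Bethe}, this has the same value at $gp'$.
The sum $\sum_jo_j$ is also the same for $p$ and $p'$.
So $p$ and $p'$ occupy the same runners, and they differ by a permutation of their nonempty components.
This proves Lemma \ref{lem:key}. \qed

\end{document}
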